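\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\flow}{\operatorname{Flow}}
\newcommand{\Ent}{\operatorname{Ent}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\vin}{v_{\mathrm{in}}}
\newcommand{\vout}{v_{\mathrm{out}}}
\numberwithin{equation}{section}

\begin{document}

\title[Approach to the Gibbs Measure]{Approach to the Gibbs Measure for 3D NLW\\ outside a Black Hole}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the radial defocusing cubic wave equation on the exterior of a Schwarzschild black hole. Take any finite energy data, add white noise to the velocity, and let the deterministic Hamiltonian flow act. We prove that the solution approaches the infinite volume Gibbs measure. Time averages of local observables converge almost surely to their Gibbs averages, with a stretched exponential bound on deviations, and the law of the solution converges along a set of times of density one.

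The initial law is singular with respect to the Gibbs measure. The nonlinearity is neither small nor cut off, and there is no damping or forcing. The theorem holds for a class of backgrounds with two ends, which includes the wormhole but not flat $\R^3$.

We first prove bounds that are uniform in time, by a stochastic Morawetz estimate and a proof that the far field is transparent. We then use entropy production along null lines and a saturation argument to identify the limit.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Consider the radial defocusing cubic wave equation (NLW) outside a Schwarzschild black hole of mass $M>0$:
\begin{equation}\label{NLW}
-\partial_t^2u+r^{-2}\partial_s(r^2\partial_su)=\big(1-\tfrac{2M}{r}\big)u^3,\qquad u:\R_t\times\R_s\to\R .
\end{equation}
Here $s$ is the tortoise coordinate, given by $dr/ds=1-2M/r$ and $r(0)=3M$. The function $v=ru$ solves
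\begin{equation}\label{1D}
\partial_t^2v-\partial_s^2v+V'(s,v)=0,\qquad V(s,v)=\tfrac12U(s)v^2+\tfrac14a(s)v^4,
\end{equation}
with $a=(1-2M/r)r^{-2}$ and $U=2Ma/r$. Primes on $V$ denote derivatives in $v$, and $V_s$ is its partial derivative in $s$. Informally, the Gibbs measure is
\[
dm_\infty=\frac1Z\exp\Big(-\int_\R\tfrac12v_t^2+\tfrac12v_s^2+V(s,v)\,ds\Big)\,dv\,dv_t .
\]

For $M=0$, \eqref{NLW} is the equation on $\R^3$ for which Xu \cite{Xu} constructed an infinite volume Gibbs measure and proved it invariant. Invariance says that equilibrium persists, but not that it is ever reached. In this paper we prove, for every $M>0$, that it is reached from data far from equilibrium.

The case $V=0$ shows what to expect. Let $W$ be a two-sided Brownian motion. The solution with data $(0,\sqrt2\,W')$ is $(W(s+t)-W(s-t))/\sqrt2$. On a bounded interval and at late times, $v_t$ and $v_s$ are independent standard white noises, as in equilibrium. The nonlinear equation has no such formula, and its nonlinearity is not a negligible perturbation at large distances. The scaling found in \cite{Xu} predicts an equilibrium amplitude $s^{1/3}$ as $s\to+\infty$, so that the force $av^3$ is of size $1/s$ and is not integrable.

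We use only the following properties of $V$.

\begin{defn}\label{twoended}
The potential $V$ is \emph{two-ended} if $a>0$ and $U\ge0$ are smooth and:
\begin{enumerate}
\item $U$ and all derivatives of $a$ and $U$ are $O(a)$, and $sa'(s)\le0$;
\item for some $s_0\ge1$ we have $-sa'(s)\gtrsim a(s)$ and $sU'(s)\le0$ when $|s|\ge s_0$;
\item each of the ends $s\to\pm\infty$ is either \emph{short range}, meaning $a=O(|s|^{-3})$, or \emph{Euclidean}, meaning $a\approx s^{-2}$ and $|a'|+|U'|=O(|s|^{-3})$.
\end{enumerate}
\end{defn}

The Schwarzschild potential has one end of each kind. The radial cubic NLW on the wormhole $ds^2+(1+s^2)\,d\omega_{S^2}^2$ has $a=(1+s^2)^{-1}$, $U=a^2$, and two Euclidean ends.

Our phase space $\mathcal X$ consists of pairs $(f,g)$ of continuous functions with $g(0)=0$, with the topology of locally uniform convergence. The pair stands for $(v,v_t)=(f,g')$. The \emph{data on an interval} are $f$ and the increments of $g$ there. Equation \eqref{1D} defines a continuous flow $\flow_t$ on $\mathcal X$ (Lemma~\ref{gwp}). A \emph{local observable} is a bounded continuous function of the data on a bounded interval.

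\begin{defn}\label{gibbs}
A probability measure on paths $\xi\in C(\R)$ is a \emph{Gibbs law} if $\xi(s)/s\to0$ in probability as $|s|\to\infty$ and, for each bounded open interval $I$, the conditional law of $\xi|_I$ given $\xi|_{I^c}$ is the Brownian bridge reweighted by $\exp(-\int_IV(s,\xi)\,ds)$.
\end{defn}

Our main result is the following.

\begin{thm}\label{main}
Let $V$ be two-ended. There is exactly one Gibbs law $\nu_\infty$. Let $m_\infty$ be the measure on $\mathcal X$ under which $f$ has law $\nu_\infty$ and $g'$ is an independent standard white noise. Then $m_\infty$ is invariant.

Let $f\in H^1_{loc}$ and $f_1\in L^2_{loc}$ satisfy, for some $\kappa>0$,
\begin{equation}\label{sublinear}
\int_{-R}^R f'^2+f_1^2+V(s,f)\,ds=O(R^{1-\kappa})\qquad\text{as }R\to\infty .
\end{equation}
Let $\mathbf v(t)\in\mathcal X$ be the solution of \eqref{1D} with data $(f,\,f_1+\sqrt2\,W')$. Then:
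\begin{enumerate}
\item Almost surely, $\frac1T\int_0^TF(\mathbf v(t))\,dt\to m_\infty(F)$ for every local observable $F$.
\item For each such $F$, each $\varepsilon>0$ and $\gamma<1$, and all sufficiently large $T$,
\[
\PP\Big(\Big|\frac1T\int_0^TF(\mathbf v(t))\,dt-m_\infty(F)\Big|>\varepsilon\Big)\le\exp(-T^\gamma).
\]
\item The law of $\mathbf v(t)$ converges weakly to $m_\infty$ as $t\to\infty$ along a set of density one.
\end{enumerate}
\end{thm}

\begin{rem}
All finite energy data for \eqref{NLW} satisfy \eqref{sublinear}. Since $v(0)$ is deterministic and the flow is invertible, the law of $\mathbf v(t)$ is singular with respect to $m_\infty$ at every time. Other temperatures follow by multiplying $v$ by a constant.

We do not treat $M=0$. The proof uses null lines running from one end to the other, and in $\R^3$ these are broken by reflection at the origin. We also do not remove the exceptional times in (3).
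\end{rem}

\subsection{General Background}
The study of Gibbs measures for Hamiltonian PDE goes back to Lebowitz, Rose, and Speer \cite{LRS} and Bourgain \cite{Bou}. For the radial NLW on the three dimensional ball, see Burq and Tzvetkov \cite{BT} and Bourgain and Bulut \cite{BB}. The cubic NLW on $\mathbb T^3$ was treated by Bringmann, Deng, Nahmod, and Yue \cite{BDNY}. In infinite volume, invariance was proved by McKean and Vaninsky \cite{McV} in one dimension, by Xu \cite{Xu} on $\R^3$, and by Bringmann \cite{Bri} for exterior equivariant wave maps.

Much less is known about convergence to equilibrium. Dudnikova, Komech, and their collaborators \cite{DKKS,DKS} proved convergence for wide classes of random data; there the equation is linear and the limit is Gaussian. Jak\v si\'c and Pillet \cite{JP} proved return to equilibrium for a finite dimensional nonlinear system coupled to a linear field. Zhang and Liu \cite{ZL} recently proved that the white noise KdV flow of Killip, Murphy, and Vi\c san \cite{KMV} is mixing, using complete integrability. Mixing gives convergence for absolutely continuous initial laws only. Nonlinear waves with added friction and noise are studied, for example, by Rey-Bellet and Thomas \cite{RT} and Tolomeo \cite{Tol}.

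In Theorem~\ref{main} the field interacts with itself throughout an infinite volume, no integrable structure is available, and the initial law is singular. We know of no earlier proof of convergence to the Gibbs measure in such a setting.

Several ideas below are borrowed. Morawetz estimates for the deterministic equation on Schwarzschild are in Blue and Soffer \cite{BS}. Identifying a Gibbs state from vanishing entropy production and commutators follows Fritz, Funaki, and Lebowitz \cite{FFL}, who studied dynamics with added noise. Extracting constant vector fields from the leading term of a polynomial drift is the saturation method of Jurdjevic and Kupka \cite{JK} and Agrachev and Sarychev \cite{AS}. Lemma~\ref{liouville} is a form of Jarzynski's identity \cite{Jar}. Gibbs measures on null lines were used for wave maps by Brze\'zniak and Jendrej \cite{BJ}.

\subsection{Reformulation of Theorem~\ref{main}}
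We pass to null coordinates and split the proof into Theorems~\ref{apriori}, \ref{null}, and \ref{flat}. Put $x=t-s$, $y=t+s$, and $L_\pm=\partial_t\pm\partial_s$. We regard functions on spacetime as functions of $(t,s)$ or of $(x,y)$, as the letters indicate. The incoming waves are
\[
w_+(y)=f(y)+g(y),\qquad w_-(x)=f(-x)-g(-x).
\]
For $t\ge0$, the forces accumulated along the two backward rays are
\[
D_\pm(t,s)=\int_0^tV'\big(s\pm\tau,v(t-\tau,s\pm\tau)\big)\,d\tau,\qquad L_\mp D_\pm=V'.
\]
Duhamel's formula says that, at fixed $x$ and at fixed $y$ respectively,
\begin{equation}\label{sde}
d_yv=\tfrac12(dw_+-D_+\,dy),\qquad d_xv=\tfrac12(dw_--D_-\,dx).
\end{equation}
Every statement below has a mirror image under $s\mapsto-s$, which exchanges the subscripts $\pm$.

\begin{defn}
Fix $\kappa\in(0,1)$ and $A\ge1$. Let $\mathcal P^+_y$ be generated by the data on $[-3T,y]$, and $\mathcal P^-_x$ by the data on $[-x,3T]$. A law on $\mathcal X$ is \emph{$T$-thermal} if on $[-3T,3T]$
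\[
dw_+=\sqrt2\,dB_++\alpha_+\,dy,\qquad dw_-=\sqrt2\,dB_-+\alpha_-\,dx,
\]
where $B_\pm$ is a Brownian motion and $\alpha_\pm$ is progressive for $\mathcal P^\pm$, and
\[
\E\int_{-3T}^{3T}\alpha_+^2+\alpha_-^2+V(s,f)\,ds\le AT^{1-\kappa}.
\]
\end{defn}

Implicit constants may depend on $V$, $\kappa$, and $A$, but not on $T$, which is always large. With $s_1=2s_0$, define a time average and a Morawetz density by
\begin{gather*}
\av{F}(s)=\frac1T\,\E\int_0^\infty\psi F(t,s)\,dt,\qquad \psi=\Big(2-\frac{t+\max(|s|,s_1)}{T}\Big)_+^4,\\
n=\frac{av^4}{1+|s|}+|V_s|.
\end{gather*}
In Section~\ref{bounds} we show that the field stays bounded on average, and that waves arriving from far away are still nearly white.

\begin{thm}\label{apriori}
There is $\theta\in(0,1)$ such that, for every $T$-thermal law and $1\le R\le T$,
\begin{gather}
\int_\R\av{n}\,ds\lesssim1,\qquad \int_{|s|\ge R}\av n\,ds\lesssim R^{-\theta},\label{A1}\\
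\int_{-R}^R\av{D_\pm^2}\,ds\lesssim R,\qquad \int_R^{2R}\av{D_\pm^2}(\pm s)\,ds\lesssim R^{1-\theta}.\label{A2}
\end{gather}
\end{thm}

In the next two theorems, $\E_T$ is the expectation for a $T$-thermal law that may depend on $T$. The weights $\omega_T:\R\to\R$ are smooth, with $\sup_T\|\omega_T^{(j)}\|_\infty<\infty$ for each $j\ge0$. Section~\ref{limit} concerns the restriction $\xi_y(s)=v(y-s,s)$ of the solution to the null line $t+s=y$.

\begin{thm}\label{null}
There is exactly one Gibbs law $\nu_\infty$. For every bounded continuous $G$ on $C(\R)$,
\[
\frac1T\int_0^T\omega_T(y)\big(\E_TG(\xi_y)-\nu_\infty(G)\big)\,dy\to0 .
\]
\end{thm}

In Section~\ref{cauchy} we return to Cauchy data and deduce Theorem~\ref{main}.

\begin{thm}\label{flat}
For every local observable $F$,
\[
\frac1T\int_0^T\omega_T(t)\big(\E_T[F\circ\flow_t]-m_\infty(F)\big)\,dt\to0 .
\]
\end{thm}

\section{Bounds uniform in time}\label{bounds}

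\subsection{Flux identities}

\begin{lem}\label{gwp}
The Cauchy problem with data in $\mathcal X$ has a unique global continuous solution. So does the problem in a forward cone with continuous data on its two sides. In both cases the solution and its Cauchy data depend continuously on the given data.
\end{lem}

\begin{proof}
Local existence, uniqueness, and stability follow from Duhamel's formula in the supremum norm. Let $v_0$ be the free wave with the given data. Then $z=v-v_0$ is $C^1$ and has zero data. On a compact triangle $v_0$ is bounded and $a\gtrsim1$. Hence the energy $e=\int\frac12(z_t^2+z_s^2)+\frac14az^4$ of a time slice obeys $e'\lesssim\int|z_t|(1+z^2)\lesssim1+e$. This bounds $z$ uniformly.
\end{proof}

For the rest of this section we fix a $T$-thermal law.

\begin{lem}\label{flux}
Let $X,Y\le N\le3T$. Then, integrating only where $t\ge0$,
\begin{equation}\label{local}
\E\int^X V(x,Y)\,dx+\E\int^YD_+^2(X,y)\,dy\lesssim_NT^{1-\kappa}.
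\end{equation}
If $\Psi$ is Lipschitz on $\{t\ge0\}$ and supported in $t+|s|<3T$, then
\begin{gather}
\E\iint(-L_-\Psi)(D_+^2-2\alpha_+D_+)-2\Psi V_s
=\E\iint 2(L_+\Psi)V+\Psi V''+2\E\int_{t=0}\Psi V,\label{M}\\
\E\iint\Psi vV'=\E\iint\Psi D_+(D_--\alpha_-)-(L_-\Psi)vD_+ .\label{vir}
\end{gather}
\end{lem}

\begin{proof}
Let $P(y)=\int\Psi V\,ds$, integrated along the ray $t+s=y$, $t\ge0$. Apply It\^o's formula at fixed $x$ using \eqref{sde}; the quadratic variation of $v$ is $dy/2$. Since $V'=L_-D_+$ and $D_+=0$ at $t=0$, integration by parts along the ray gives
\begin{align*}
4\,dP={}&2\Psi V|_{t=0}\,dy-2\Big(\int(L_-\Psi)D_+\,ds\Big)dw_+\\
&+\int\big[2(L_+\Psi)V+2\Psi V_s+\Psi V''+(L_-\Psi)D_+^2\big]ds\,dy .
\end{align*}
First take $\Psi=e^{-Cy}\chi(x)$, with $\chi$ nonincreasing and approximating $1_{x\le X}$. As $|V_s|+V''\lesssim V+a$, a large $C$ absorbs these two terms. Stopping the martingale and using Fatou's lemma gives \eqref{local}. The stochastic integral is therefore a true martingale, and \eqref{M} follows.

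For \eqref{vir}, fix $y$ and write $\int\Psi vV'\,dx=-2\int D_+\,d_x(\Psi v)$. Now use the second equation in \eqref{sde}, noting that $D_+(x,y)$ is $\mathcal P_x^-$-measurable.
\end{proof}

\subsection{A Morawetz estimate}
Let $e_j$ be the integral of $\av n$ over $2^j\le1+|s|<2^{j+1}$, and put
\[
\Phi=1+\sum_{j\ge0}\sqrt{e_j},\qquad \mu(t,s)=\int_0^tV''\big(s+\tau,v(t-\tau,s+\tau)\big)\,d\tau .
\]
By \eqref{local}, $\Phi$ is finite. Our goal is $\Phi\lesssim1$. On each dyadic interval $\int av^2\lesssim(\int n)^{1/2}$, and for $s\ge s_1$ the weight $\psi$ depends only on $y$. Therefore
\begin{equation}\label{mu}
\int_\R\av{V''}\lesssim\Phi,\qquad \av{\mu}(s)=\int_s^\infty\av{V''},\qquad \av{\mu^2}(s)\lesssim\Phi^2\qquad(s\ge s_1).
\end{equation}

\begin{lem}\label{morawetz}
We have $\sum_je_j\lesssim\Phi$, and $\av{D_\pm^2}\lesssim\av V+\Phi$ almost everywhere. For almost every $s\ge s_1$,
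\begin{equation}\label{F}
\av{D_+^2-2\alpha_+D_+}(s)+2\int_s^\infty\av{|V_s|}\le2\av V(s)+\av\mu(s)+CT^{-\kappa}.
\end{equation}
\end{lem}

\begin{proof}
Note that $L_\pm\psi\le0$. If $\Psi=\chi(s)\psi$ with $0\le\chi\le1$, the term of \eqref{M} containing $L_+\psi$ has a favorable sign. The term containing $L_-\psi$ is at least $-CT^{1-\kappa}$, because $D_+^2-2\alpha_+D_+\ge-\alpha_+^2$. Thus
\begin{equation}\label{Mchi}
\int\chi'\av{D_+^2-2\alpha_+D_+}-2\int\chi\av{V_s}\le2\int\chi'\av V+\int\chi\av{V''}+CT^{-\kappa}.
\end{equation}
Letting $\chi$ tend to $1_{(s,\infty)}$ proves \eqref{F}.

Next take $\chi'=\varphi=c(s_1^2-s^2)_+^4$, with $\chi(-\infty)=0$ and $\chi(\infty)=1$. Put $I=\int\varphi\av{D_+^2+D_-^2}$ and $I'=\int\varphi\av{av^4}$. Add \eqref{Mchi} to its mirror image. The density $-(2\chi-1)V_s$ is $\gtrsim n$ for $|s|\ge s_0$, and is at least $-Cv^2$ for $|s|\le s_0$. Hence, for any $\varepsilon>0$,
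\[
(1-\varepsilon)I+c\int_{|s|\ge s_0}\av n\le(1+\varepsilon)I'+C_\varepsilon\Phi .
\]
In \eqref{vir} take $\Psi=\varphi\psi$, for which $|L_-\Psi|\lesssim\Psi^{3/4}$. Young's inequality gives
\[
(1-\varepsilon)I'\le(\tfrac12+\varepsilon)I+C_\varepsilon .
\]
For small $\varepsilon$ these inequalities imply $\int\av n\lesssim\Phi$. Inserting this in \eqref{Mchi}, with $\chi\to1_{(s,\infty)}$ for arbitrary $s$, bounds $\av{D_+^2}$.
\end{proof}

\subsection{Transparency of the far field}
There are about $\log T$ dyadic scales, so Lemma~\ref{morawetz} alone gives only $\Phi\lesssim\log T$. The loss comes from the It\^o term $\av\mu$ in \eqref{F}. We now show that $\av{D_+^2}$ cancels it. In physical terms, the far field absorbs almost none of the incoming noise.

\begin{lem}\label{transparent}
There is $\delta\in(0,\kappa/2)$ such that $\av\mu(R)\le\av{D_+^2}(R)+C\Phi^2R^{-\delta}$ for $s_1\le R\le2T$.
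\end{lem}

\begin{proof}
By \eqref{mu} we may assume that $R$ is large. At a short range end, Cauchy--Schwarz gives $\av\mu(R)\lesssim\Phi R^{-1/2}$, so we assume that the end is Euclidean. We drop the subscripts $+$.

Let $K=R^{\kappa/100}$. For $y_0\ge R$ put $y_1=y_0+K$ and $x_1=y_1-2R$. We work in the rectangle $[-y_0,x_1]\times[y_0,y_1]$, where $s\ge R-K/2$. Its corner $(x_1,y_1)$ lies on $s=R$. By the \emph{mean} of a quantity we understand $\frac1T\E\int_R^\infty(\cdot)\,\psi(y_1)\,dy_0$. Since $\psi(y_1)\le\psi(y)$ for $y\le y_1$, means are controlled by the averages $\av\cdot$.

\emph{Step 1: freezing the coefficients.} Let $h(x,y)=v(x,y)-v(x,y_0)$ and $\mu_0(x)=\mu(x,y_0)$, and write $\mu_1=\mu_0(x_1)$. Define the operator $\mathcal JF(x)=\int_{-y_0}^xF\,d\mu_0$ and the remainder $\mathcal E$ by
\[
D(x,y)=D(x,y_0)+\mathcal Jh+\mathcal E .
\]
Then \eqref{sde} is a linear equation for $h$, and variation of constants gives
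\[
\mathcal Jh(\cdot,y_1)=\frac12\int_{y_0}^{y_1}e^{-(y_1-y)\mathcal J/2}\mathcal J\big[dw-(D(\cdot,y_0)+\mathcal E)\,dy\big].
\]
Summing the exponential series, with $J_0,J_1$ the Bessel functions,
\[
e^{-\tau\mathcal J/2}\mathcal JF(x_1)=\int_{-y_0}^{x_1}J_0\Big(\sqrt{2\tau(\mu_1-\mu_0(x))}\Big)F(x)\,d\mu_0(x).
\]
This is at most $\mu_1\sup|F|$ in size. For $F=1$ it equals $\Gamma(\tau)=\sqrt{2\mu_1/\tau}\,J_1(\sqrt{2\tau\mu_1})$. Hence
\begin{equation}\label{decomp}
D(x_1,y_1)=Z_0+Z_1+Z_2,\qquad Z_1=\frac1{\sqrt2}\int_{y_0}^{y_1}\Gamma(y_1-y)\,dB(y),
\end{equation}
where $Z_0$ is $\mathcal P_{y_0}$-measurable and
\begin{equation}\label{Z2}
|Z_2|\le|\mathcal E(x_1,y_1)|+\mu_1\int_{y_0}^{y_1}\big(\sup_x|\mathcal E|+|\alpha|\big)\,dy .
\end{equation}
Given $\mathcal P_{y_0}$, the variable $Z_1$ is a centered Gaussian. Since $\int_0^\infty J_1^2(z)\,dz/z=\frac12$ and $J_1^2(z)\lesssim1/z$, its variance satisfies
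\begin{equation}\label{var}
\mu_1-C\sqrt{\mu_1/K}\le2\mu_1\int_0^{\sqrt{2K\mu_1}}J_1^2(z)\frac{dz}z\le\mu_1 .
\end{equation}

\emph{Step 2: the remainder.} We have $|\mathcal E(x,y)|\le b(y)+\mathcal E_*$. Here $b(y)$ is the integral of $|V'|$ over the part of the ray where $0\le t\le K$ and $x\le-R$; it accounts for the segment $-y\le x\le-y_0$. The second term is
\[
\mathcal E_*=\sup_{y_0\le y\le y_1}\int_{-y_0}^{x_1}\big|V'(x,y)-V'(x,y_0)-V''(x,y_0)h\big|\,dx .
\]

To bound $b$, use \eqref{M} with $\Psi=(2K-t)_+\chi_1(x)\chi_2(y)$. Take $\chi_1,\chi_2$ nonincreasing, equal to $1$ for $x\le-R$ and $y\le2T$, and equal to $0$ for $x\ge-s_0$ and $y\ge5T/2$. On the support of $\Psi$ we have $V_s\le0$ and $L_-\Psi\le0$, as well as $-L_+\Psi\ge\chi_1\chi_2$ and $\Psi V''\le\chi_1\chi_2(V+CK^2a)$. So
\[
\E\iint_{t\le2K}\chi_1\chi_2V\lesssim KT^{1-\kappa}+K^3 .
\]
As $|V'|\lesssim V+a$, this gives $\frac1T\E\int^{2T}b\,dy\lesssim K^3T^{-\kappa}$.

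To bound $\mathcal E_*$, extend $D$, $V$, $V'$ by zero to $t<0$. For $\ell=2^j(R-K/2)$, $j\ge0$, let $S=\{x:\ell\le(y_0-x)/2\le2\ell\}$ and
\[
Y_\ell=1+\sup_{[y_0,y_1]}|w-w(y_0)|^2+\frac1\ell\int_SV(x,y_0)\,dx+\frac1\ell\int_{y_0}^{y_1}\!\!\int_S(D^2+V)\,dx\,dy .
\]
By Lemma~\ref{morawetz}, $Y_\ell$ has mean $O(K^2\Phi)$. Write $2h=w(y)-w(y_0)-\tilde h$, where $\tilde h=\int_{y_0}^yD\,dy'$. Then $\int_S\tilde h^2\le K\ell Y_\ell$. Since $2\partial_xD=V'$ and $|V'|\lesssim\ell^{-1/2}(V+\ell^{-2})^{3/4}$, H\"older's inequality bounds the oscillation of $\tilde h$ on a subinterval of length $\ell^{1/3}$ by $CK\ell^{1/3}Y_\ell$. Together these give $\sup_S|\tilde h|\lesssim K\ell^{1/3}Y_\ell$. With $v_0=v(\cdot,y_0)$ and $S'=S\cap[-y_0,x_1]$, we obtain
\[
\ell^{-2}\int_{S'}|h|^3\lesssim K^2\ell^{-2/3}Y_\ell^2,\qquad \ell^{-2}\int_{S'}|v_0|^3\lesssim\ell^{1/2}Y_\ell^{3/4}.
\]
On $S'$ the integrand in $\mathcal E_*$ is
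\[
\lesssim\ell^{-2}\big(|v_0|h^2+|h|^3\big)+K\ell^{-3}\big(1+|v_0|^3+|h|^3\big).
\]
By H\"older's inequality, $\mathcal E_*\lesssim K^3\sum_\ell\ell^{-1/4}Y_\ell^2$. Thus $\mathcal E_*^{1/2}$ has mean $O(K^{7/2}\Phi R^{-1/8})$. Now \eqref{Z2}, \eqref{mu}, and Cauchy--Schwarz show that $|Z_2|^{1/4}$ has mean $O(K^3\Phi R^{-\kappa/16})$.

\emph{Step 3: conclusion.} From \eqref{decomp},
\[
D(x_1,y_1)^2\ge\min\big((Z_0+Z_1)^2,K^2\big)-2K^{7/4}|Z_2|^{1/4}.
\]
Translating a centered Gaussian increases its absolute value stochastically. By \eqref{var}, the conditional expectation of the minimum is therefore at least $\mu_1-C\sqrt{\mu_1/K}-3\mu_1^2/K^2$.

The mean of $\mu_1^2$ is $O(\Phi^2)$. Also, $\mu_1$ is at least the value of $\mu$ where the ray $y_0$ meets $s=R$, and $\psi(y_0)-\psi(y_1)\lesssim KT^{-1}\psi(y_0)^{3/4}$. By Cauchy--Schwarz, the mean of $\mu_1$ is at least $\av\mu(R)-CK\Phi/T$. Altogether,
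\[
\av\mu(R)-\av{D^2}(R)\lesssim\Phi^2\big(K/T+K^{-1/2}+K^5R^{-\kappa/16}\big).
\]
The choice of $K$ finishes the proof.
\end{proof}

\subsection{Proof of Theorem~\ref{apriori}}
For $s\ge s_1$ let $N(s)=\int_s^\infty\av{|V_s|}$, which vanishes beyond $2T$. We have $\av V\lesssim-sN'+s^{-2}$, and Lemma~\ref{morawetz} gives $|\av{\alpha_+D_+}|\lesssim\av V+\Phi T^{-\kappa/2}$. By \eqref{F} and Lemma~\ref{transparent},
\[
N\le-CsN'+C\Phi^2s^{-\delta}.
\]
For small $\theta>0$ this implies $(s^{2\theta}N)'\lesssim\Phi^2s^{2\theta-\delta-1}$, and so $N\lesssim\Phi^2s^{-2\theta}$. Using the mirror image as well, $e_j\lesssim\Phi^22^{-2\theta j}$. Since $\sum e_j\lesssim\Phi$, for every $J\ge1$ we have
\[
\Phi\lesssim\sqrt{J\Phi}+\Phi\,2^{-\theta J}.
\]
A large fixed $J$ gives $\Phi\lesssim1$, and hence \eqref{A1}. The first bound in \eqref{A2} follows from Lemma~\ref{morawetz}. Finally, \eqref{A1} gives $\av\mu(s)\lesssim s^{-\theta/2}$, and \eqref{F} gives $\av{D_+^2}\lesssim\av V+\av\mu+T^{-\kappa}$. This proves the second bound in \eqref{A2}, after decreasing $\theta$.\qed

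\section{Identification of the limit on null lines}\label{limit}

In this section we prove Theorem~\ref{null}. The process $\xi_y$ is driven by a single Brownian motion, which moves it in the direction of the constant function. We show that any limit obeys the Gibbs integration by parts formula in that direction, and then generate all other directions.

\subsection{Compactness}
For a weight $\omega$, let $\nu_T^\omega=\frac1T\int_0^T\omega(y)\operatorname{Law}(\xi_y)\,dy$. We freely discard bounded ranges of $y$, so that the points under consideration have $t\ge0$ and $\psi\gtrsim1$. Fix an even cutoff $\chi\in C_c^\infty(-2,2)$ that equals $1$ on $[-1,1]$ and is nonincreasing on $[0,\infty)$. Put $\chi_R=\chi(\cdot/R)$.

By the second equation in \eqref{sde} and Theorem~\ref{apriori}, the $C^{1/3}$ norm of $\xi$ on any bounded interval has bounded expectation under $\nu_T^1$. So any sequence $T\to\infty$ has a subsequence along which $\nu^1_T$ converges weakly to a probability measure $\nu$, and the measures with weights $\omega_T^{(j)}$ converge to signed measures $\lambda_j$ with $|\lambda_j|\le C_j\nu$. Let
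\[
\cM=\{0,\nu,\lambda_0,\lambda_1,\dots\},\qquad \dot0=\dot\nu=0,\qquad\dot\lambda_j=\lambda_{j+1}.
\]

Integrating \eqref{sde} along an outgoing ray from $|s|\le1$, and using Theorem~\ref{apriori}, gives
\begin{equation}\label{tempered}
\nu(|\xi(s)|)\lesssim(1+|s|)^{1-\theta/2}.
\end{equation}
Along a ray we have $\partial_sD_+=-V'$. Hence, for $|s|\le R$, the integral $\int_s^\infty\chi_RV'(\xi_y)$ differs from $D_+$ by an average of $D_+$ over $[R,2R]$. By \eqref{A2} and Fatou's lemma, these integrals converge as $R\to\infty$ to a limit $D(s)$, with error tending to zero in $L^2(\nu)$, and
\begin{equation}\label{Dnu}
\int_{-R}^R\nu(D^2)\,ds\lesssim R,\qquad\int_R^{2R}\nu(D^2)\,ds\lesssim R^{1-\theta}.
\end{equation}
The bounds \eqref{A1} also pass to $\nu$. Cauchy--Schwarz on dyadic intervals then shows that
\begin{equation}\label{integrable}
\begin{gathered}
\int a(1+\xi^2)\in L^2(\nu),\\
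\int a(1+\xi^2)|D|+(a^2+|a'|)|\xi|^3\in L^1(\nu).
\end{gathered}
\end{equation}

The variables $\int\chi_RV'=\int\chi_R'D$ are bounded in $L^2(\nu)$. By Mazur's lemma there are convex combinations $\chi^{(j)}$ of the $\chi_R$, $R\ge j$, such that $\int\chi^{(j)}V'$ converges in $L^2(\nu)$ to some $D_\infty$. After passing to a subsequence, the limits defining $D$ and $D_\infty$ exist almost surely along $\chi^{(j)}$. We work on the set where they exist and the integrals in \eqref{integrable} are finite. This set is invariant under adding a bounded continuous function to $\xi$.

Let $\mathcal S$ be the space of smooth functions that are $O(a)$ together with each derivative, and let $\mathcal H=\{h:h'\in\mathcal S\}$. Let $\Lambda$ be the span of the functionals
\[
1,\qquad\int\varphi\xi,\qquad\int\varphi\xi^2,\qquad\int hV':=h(-\infty)D_\infty+\int h'D,
\]
with $\varphi\in\mathcal S$ and $h\in\mathcal H$. Write $\partial_h$ for the derivative in the direction $h$, and $X=\partial_1$. For $h\in\mathcal H$, the operator $\partial_h$ maps $\Lambda$ to itself and lowers the degree.

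Let $\cC$ consist of the functions $G=g(\ell_1,\dots,\ell_m)$, where $\ell_i\in\Lambda$ and $g$ is smooth and bounded with bounded derivatives. The transport operator $\cT$, formally $\partial_{-\xi'/2}$, is defined by the chain rule and
\[
\cT\int\varphi\xi^j=\frac12\int\varphi'\xi^j,\qquad\cT\int hV'=\frac12\int h'V'+hV_s' .
\]
Call $G$ \emph{good} if $g$ and all coefficients of the $\ell_i$ have compact support, and $\ell_1=\int\varphi\xi^2$, where $\varphi\ge0$ is positive on the supports of the other coefficients. For good $G$, It\^o's formula gives
\begin{equation}\label{ito}
dG(\xi_y)=\big(\cT G-\tfrac12\partial_{D_+}G+\tfrac14X^2G\big)dy+\tfrac12XG\,dw_+ .
\end{equation}
Here $XG$ and $X^2G$ are bounded. On an interval $I$ we have $\sup_I|D_+|\lesssim_I\int_I|D_+|+|V'|$. So the drift in \eqref{ito} is bounded in $L^{4/3}$ on average over $y\le T$.

\subsection{Entropy production}

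\begin{lem}\label{production}
If $G$ is good and $\lambda\in\cM$, then $\lambda(XG)=\lambda(GD_\infty)$.
\end{lem}

\begin{proof}
Let $\omega$ be the weight that produces $\lambda$. Suppose that $G$ depends only on $\xi|_{[-R,R]}$, and let $\rho\in[R,2R]$. With $T'=T+2\rho$, consider the hexagon
\[
\Omega=\{|s|\le\rho,\ 1\le x\le T',\ 1\le y\le T'\}.
\]
Let $D_\pm^*$ be the value of $D_\pm$ at the point where the corresponding ray enters $\Omega$. Let $c$ and $c'$ be the values of $v$ at the bottom and top vertices. For $x,y\in[1,T']$, put $\vin=c+p(y)+q(x)$, where $p(1)=q(1)=0$ and
\[
dp=\tfrac12(dw_+-D_+^*\,dy),\qquad dq=\tfrac12(dw_--D_-^*\,dx).
\]
By Duhamel's formula, $v$ agrees on $\Omega$ with the solution of \eqref{cutoff} whose incoming free wave is $\vin$. Write its outgoing free wave as $\vout=c'+\hat p(y)+\hat q(x)$, with $\hat p(T')=\hat q(T')=0$. For $1+2\rho\le y\le T$,
\begin{equation}\label{out}
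d\hat p=\tfrac12\big(dw_+-D_+|_{s=-\rho}\,dy\big).
\end{equation}

Let $\mathbf m$ be the free measure of Appendix~\ref{appB}, and let $\mathbf m_1$ be the probability measure $\pi^{-1}(1+c^2)^{-1}\mathbf m$. Put
\[
\eta^2=\av{D_+^2}(\rho)+\av{D_-^2}(-\rho)+C_RT^{-\kappa}.
\]
We claim that
\begin{equation}\label{cost}
\Ent(\operatorname{Law}\vin\,|\,\mathbf m_1)+\E\int_{\partial_-\Omega}V\,ds+\E\log(1+c'^2)\lesssim T\eta^2 .
\end{equation}
Use the filtration generated by the data on $[-\tau,\tau]$, $\tau\ge1$. In it $(w_+,w_-)/\sqrt2$ is a planar Brownian motion plus the projections of the drifts. Indeed, the covariation vanishes, because the increments of $w_-$ on $[0,3T]$ are $\mathcal P_0^+$-measurable. The processes $D^*_\pm$ are adapted, and $c$ is known at $\tau=1$. By Proposition~\ref{entropy} and \eqref{local}, the entropy of $(p,q)$ given $c$ is $O(T\eta^2)$.

Applying \eqref{sde} along $x=1$, $0\le y\le1$, shows likewise that, given $\mathcal P_0^+$, the law of $c$ has expected entropy $O(T^{1-\kappa})$ relative to a Gaussian of variance $\frac12$. Moreover, $\E|c|\lesssim T$ by \eqref{local}, and
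\[
c'=c+p(T')+q(T')-\tfrac12\iint_\Omega V'
\]
satisfies $\E|c'|\lesssim_RT(1+\eta)$. So the logarithmic terms are harmless. The integral of $V$ is bounded by \eqref{local}. This proves \eqref{cost}.

For a partition $(y_i)$ of $[1+2\rho,T]$, let
\[
Z=\sum_i\omega(y_i)\,G(\xi_{y_{i+1}})\,\big(\hat p(y_{i+1})-\hat p(y_i)\big).
\]
Solving \eqref{cutoff} backward expresses $G(\xi_{y_{i+1}})$ as a function of $c'$, $\hat q$, and $\hat p|_{[y_{i+1},T']}$. We set this function to zero where there is no solution. If $\vout$ is distributed according to $\mathbf m$, then $Z$ is a backward martingale with conditionally Gaussian increments. Hence, for $\beta\in\R$,
\[
\int\frac{e^{\beta Z}}{1+c'^2}\,d\mathbf m(\vout)\le\pi\exp\big(\beta^2\|\omega\|_\infty^2\|G\|_\infty^2T/4\big).
\]
Apply Lemma~\ref{liouville}, and then Proposition~\ref{entropy}(1) to $\beta Z-\log(1+c'^2)-\int_{\partial_-\Omega}V$. With \eqref{cost}, this gives $\beta\,\E_TZ\lesssim T(\eta^2+\beta^2)$. Taking $\beta=\pm\eta$ yields $|\E_TZ|\lesssim T\eta$, with a constant independent of $R$.

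Now let the mesh tend to zero. By \eqref{ito} and \eqref{out},
\[
\E_TZ\to\frac12\E_T\int\omega\,\big[XG+G\,(\alpha_+-D_+|_{s=-\rho})\big]dy .
\]
Average over $\rho$ against $-\chi_R'$, use \eqref{A2}, and let $T\to\infty$. We obtain
\[
\Big|\lambda(XG)-\lambda\Big(G\int\chi_RV'\Big)\Big|\lesssim R^{-\theta/2}.
\]
The lemma follows on taking convex combinations.
\end{proof}

Put $k(s)=\frac14D_\infty-\frac12D(s)$ and $\cK=\cT+\partial_k$.

\begin{prop}\label{two}
For all $G\in\cC$ and $\lambda\in\cM$,
\[
\lambda(XG)=\lambda(GD_\infty),\qquad\lambda(\cK G)=-\dot\lambda(G).
\]
\end{prop}

\begin{proof}
For good $G$, multiply \eqref{ito} by the weight, integrate over $y\le T$, and divide by $T$. Replace $D_+$ by $\int_s^\infty\chi_RV'$, at a cost $O(R^{-\theta/2})$. The resulting drift is continuous in $\xi$ and uniformly integrable. Letting $T\to\infty$ and then $R\to\infty$ gives
\[
\lambda\big(\cT G-\tfrac12\partial_DG+\tfrac14X^2G\big)=-\dot\lambda(G).
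\]
This identity and Lemma~\ref{production} extend to all $G\in\cC$ with compactly supported coefficients. To see this, adjoin a suitable $\int\varphi\xi^2$ to the list $(\ell_i)$, multiply by $\prod_i\chi(\ell_i/N)$, and let $N\to\infty$, using \eqref{integrable}. The same truncation applied to $XG$ gives $\lambda(X^2G)=\lambda(D_\infty XG)$. This proves both claims for such $G$.

For general $\ell\in\Lambda$, let $\ell^{(j)}$ be obtained by multiplying its coefficients by $\chi^{(j)}$. By \eqref{Dnu}, \eqref{integrable}, and the choice of $\chi^{(j)}$, the variables $\ell^{(j)}$, $X\ell^{(j)}$, $\cK\ell^{(j)}$ converge in $L^1(\nu)$ to $\ell$, $X\ell$, $\cK\ell$. In the last of these, the cutoff error $\int\chi_R'hV'$ is bounded by $C\int_{|s|\ge R}(n+a)$, which tends to zero in $L^1(\nu)$.
\end{proof}

\subsection{Saturation}
Let $E=\int\frac12\xi'^2+V$ be the formal energy. For $h\in\mathcal H$, its derivative and its increment are well defined elements of $\Lambda$:
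\[
\partial_hE=\int hV'-\int h''\xi,\qquad\Delta_h(\xi)=\int_0^1\partial_hE(\xi+ch)\,dc .
\]
Call $h\in\mathcal H$ \emph{admissible} if $\lambda(\partial_hG)=\lambda(G\,\partial_hE)$ for all $G\in\cC$ and $\lambda\in\cM$. The admissible functions form a vector space, which contains $1$ by Proposition~\ref{two}.

\begin{prop}\label{saturation}
Every smooth $h$ with $h'$ compactly supported is admissible. For admissible $h$, $\lambda\in\cM$, and $F\in L^1(\nu)$,
\begin{equation}\label{quasi}
\int F(\xi+h)\,e^{-\Delta_h(\xi)}\,d\lambda=\int F\,d\lambda .
\end{equation}
\end{prop}

\begin{proof}
Let $h$ be admissible. Take $G=g(\ell_1,\dots,\ell_m)$ with $g\in C_c^\infty$, where the span of $1$ and the $\ell_i$ contains $\partial_hE$ and is stable under $\partial_h$. Every finite list extends to such a list, so these $G$ suffice for testing, by the truncation used above.

The function $G_c=G(\cdot+ch)e^{-\Delta_{ch}}$ belongs to $\cC$, and $\partial_cG_c=\partial_hG_c-G_c\,\partial_hE$. So $\lambda(G_c)$ does not depend on $c$. A monotone class argument gives \eqref{quasi}, first for $\nu$ and then for all $\lambda$.

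Apply the second identity of Proposition~\ref{two} to $(Ge^{\Delta_{ch}})(\cdot-ch)$, and change variables on both sides by \eqref{quasi}. We get
\begin{equation}\label{poly}
\lambda\big(\cK_cG+G\,\cK_c\Delta_{ch}\big)=-\dot\lambda(G)\qquad\text{for all }c\in\R,
\end{equation}
where $\cK_c$ is the vector field $\cK$ evaluated at $\xi+ch$. To write it out, let
\begin{gather*}
F_1=hV'',\qquad F_2=3ah^2\xi,\qquad F_3=ah^3,\\
JF(s)=\frac14\Big(\int_{-\infty}^sF-\int_s^\infty F\Big).
\end{gather*}
The operator $J$ is antisymmetric, and $(JF)'=F/2$. Then $\cK_c=\cT+\partial_{k_c}$ with
\[
k_c=k+c\,(JF_1-h'/2)+c^2JF_2+c^3JF_3 .
\]
The gradient of $\Delta_{ch}$ is $c(F_1-h'')+c^2F_2+c^3F_3$, and the coefficient of $c^3$ in $\Delta_{ch}$ is $\int F_3\xi$. So the coefficient of $c^3$ in $\cK_c\Delta_{ch}$ is
\[
\frac12\int F_3'\xi+\int kF_3+\int(JF_1-h'/2)F_2+\int(JF_2)(F_1-h'').
\]
The last two integrals cancel, by antisymmetry and one integration by parts. Put $h_*=JF_3\in\mathcal H$. Since $h_*(\infty)=-h_*(-\infty)$,
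\[
\int kF_3=2\int kh_*'=-h_*(-\infty)D_\infty-\int h_*'D=-\int h_*V'.
\]
The coefficient is therefore $-\partial_{h_*}E$. The left side of \eqref{poly} is a polynomial in $c$ and the right side is constant. The vanishing of its $c^3$ term says exactly that $h_*=J(ah^3)$ is admissible.

Apply this to $1+\varepsilon h$ and extract the term linear in $\varepsilon$. It follows that $J(ah)$ is admissible. By induction, every polynomial in $\sigma(s)=\int_{-\infty}^sa$ is admissible.

If $h'$ has compact support, then $h=H(\sigma)$ with $H$ smooth on $[0,\sigma(\infty)]$. Approximate $H$ by polynomials $H_j$ in $C^2$, and let $h_j=H_j(\sigma)$. Then $h_j-h$, $(h_j-h)'/a$, and $(h_j-h)''/a$ tend to zero uniformly. By \eqref{integrable}, $h$ is admissible.
\end{proof}

\subsection{Proof of Theorem~\ref{null}}
We first show that $\nu$ is a Gibbs law. The growth condition is \eqref{tempered}. Formula \eqref{quasi} for $\nu$ extends to compactly supported piecewise linear $h$. Indeed, mollification and Fatou's lemma give one inequality, and the same inequality for $-h$ gives the other.

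On a bounded interval $I$, expand $\xi$ minus its linear interpolant in the Faber--Schauder basis, normalized in $\dot H^1$. Condition on $\xi|_{I^c}$ and on the coefficients beyond level $N$. By \eqref{quasi}, the remaining coefficients $z$ have density proportional to $\exp(-\frac12|z|^2-\int_IV)$. The part of $\xi$ beyond level $N$ tends to zero uniformly, because $\xi$ is continuous. So these conditional laws converge weakly to the reweighted bridge. Thus $\nu$ is a Gibbs law. The same argument applies to $2C_0\nu+\lambda_0$, after normalization.

We next prove uniqueness. Let $P_{z,b}$ be the reweighted bridge on $[0,R]$ from $z$ to $b$, and let $b\le b'$. Apply Proposition~\ref{holley} to lattice approximations. It shows that $P_{z,b'}$ stochastically dominates $P_{z,b}$. Since $V$ is convex, it also shows that $P_{z,b'}$ is dominated by the translate of $P_{z,b}$ by $(b'-b)s/R$. The two laws can therefore be coupled with
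\[
\E|\xi(s)-\tilde\xi(s)|\le(b'-b)s/R .
\]
Under a Gibbs law, $\xi(\pm R)/R\to0$ in probability. Hence its conditional law given $\xi(0)=z$ is the limit, in probability, of two independent reweighted bridges from $z$ to $0$ at $\pm R$.

The law of $\xi(0)$ is equivalent to Lebesgue measure. So any two Gibbs laws are equivalent, with a density depending only on $\xi(0)$. They have the same conditional laws on $(-1,1)$, so this density is also a function of $\xi$ outside $(-1,1)$. Given the latter, $\xi(0)$ has a positive density. The density of one Gibbs law with respect to the other is thus constant, which proves uniqueness.

It follows that $\nu=\nu_\infty$ and $\lambda_0=\lambda_0(1)\nu_\infty$. Since the sequence $T\to\infty$ was arbitrary, Theorem~\ref{null} is proved.\qed

\section{Convergence of the Cauchy data}\label{cauchy}

\begin{lem}\label{cone}
Let $\Omega$ be a triangle with two null sides and horizontal top side $I$. If the data on the null sides, viewed as a function of $s\in I$, have law $\nu_\infty|_I$, then the Cauchy data on the top side have law $m_\infty|_I$.
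\end{lem}

\begin{proof}
Under $\mathbf m$, the trace on the null sides is a standard Brownian path in $s$ with Lebesgue distributed starting point. By Definition~\ref{gibbs}, $\nu_\infty|_I$ has density $\rho\,e^{-\int_IV}$ relative to this measure, where $\rho$ depends only on the two endpoint values. These values are common to the null sides and the top side.

Let $F\ge0$ be a Borel function of the Cauchy data on $I$. Apply Lemma~\ref{liouville} to $F\rho\,e^{-\int_IV}$, evaluated on the top side. It shows that the image of $\nu_\infty|_I$ is at most $m_\infty|_I$. Both are probability measures, so they are equal.
\end{proof}

\begin{lem}\label{drift}
Under $\nu_\infty$, in the filtration generated by $\xi|_{(-\infty,s]}$, the path $\xi$ is a Brownian motion plus a drift whose second moment is at most $\nu_\infty(D(s)^2)$.
\end{lem}

\begin{proof}
Let $s<s'$, and let $G$ depend on $\xi|_{(-\infty,s]}$. In Proposition~\ref{saturation}, let $h$ vanish on $(-\infty,s]$ and let $h'$ approximate $1_{[s,s']}$. This gives
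\[
\nu_\infty\Big(G\cdot\Big(\xi(s')-\xi(s)+\int_s^{s'}D\Big)\Big)=0 .
\]
So $\xi$ is a continuous martingale plus the integral of the projection of $-D$. Its quadratic variation is $ds$ by Definition~\ref{gibbs}, and L\'evy's theorem applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{flat}]
Let $F$ depend on the data on $[-\tau,\tau]$. For $R>\tau$, let $\zeta_y(s)$ be the trace of $v$ on the cone $t=y-R+|s-R|$. It equals $\xi_y$ for $s\le R$. By Lemma~\ref{gwp} and finite speed of propagation,
\[
F\circ\flow_{y+\tau}=F_R\big(\zeta_y|_{[-\tau,R+\tau]}\big)
\]
for a continuous $F_R$ with $\|F_R\|_\infty\le\|F\|_\infty$. Lemma~\ref{cone} gives $\nu_\infty(F_R)=m_\infty(F)$.

Let $\hat F_R(\xi)$ be the expectation of $F_R$ when $\xi$ is continued beyond $R$ by an independent Brownian motion. On $[R,R+\tau]$ the path $\zeta_y$ obeys the first equation in \eqref{sde}. Proposition~\ref{entropy} therefore gives
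\[
\frac1T\int_R^T\big|\E_TF_R(\zeta_y)-\E_T\hat F_R(\xi_y)\big|\,dy\lesssim_F\Big(\int_R^{R+\tau}\av{D_+^2}\,ds+T^{-\kappa}\Big)^{1/2}.
\]
In the same way, by Lemma~\ref{drift},
\[
|\nu_\infty(F_R)-\nu_\infty(\hat F_R)|\lesssim_F\Big(\int_R^{R+\tau}\nu_\infty(D^2)\,ds\Big)^{1/2}.
\]
Apply Theorem~\ref{null} to $\hat F_R$ with weight $\omega_T(\cdot+\tau)$, and average over $R\in[S,2S]$. By \eqref{A2} and \eqref{Dnu}, the quantity in Theorem~\ref{flat} has upper limit $O(S^{-\theta/2})$ in absolute value. Let $S\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
The Gibbs law exists and is unique by Theorem~\ref{null}. We may assume $\kappa<1$. The law of the data is $T$-thermal for all large $T$, with $\alpha_+=f'+f_1$. By Theorem~\ref{flat} with $\omega_T=1$, the measure $m_\infty$ is the Ces\`aro limit of the laws of $\mathbf v(t)$. Since the flow is continuous, $m_\infty$ is invariant.

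Suppose that (2) fails. After replacing $F$ by $-F$ if necessary, the events
\[
A_T=\Big\{\frac1T\int_0^TF(\mathbf v(t))\,dt>m_\infty(F)+\varepsilon\Big\}
\]
have probability at least $\frac12\exp(-T^\gamma)$ along a sequence $T\to\infty$. The measure $\PP(\cdot\,|A_T)$ has entropy at most $T^\gamma+1$ relative to $\PP$. By Proposition~\ref{entropy}(3), in each of the two filtrations it gives $W$ a drift of expected energy at most $2T^\gamma+2$. So the conditioned laws are $T$-thermal, with $\kappa$ replaced by $\min(\kappa,1-\gamma)$. Theorem~\ref{flat} now contradicts the definition of $A_T$. This proves (2).

Statement (1) follows from (2) and the Borel--Cantelli lemma, applied along integer $T$ to a countable convergence determining family of local observables.

For (3), put $\phi(t)=\E F(\mathbf v(t))-m_\infty(F)$. Let $\eta\in C_c^\infty$ be an even probability density. Theorem~\ref{flat} with $\omega_T=\phi*\eta*\eta$ gives $\frac1T\int_0^T|\phi*\eta|^2\to0$. The function $F_\eta=\int\eta(\tau)F\circ\flow_\tau\,d\tau$ is a local observable, so
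\[
\limsup_{T\to\infty}\frac1T\int_0^T|\phi-\phi*\eta|\,dt\le m_\infty(|F-F_\eta|).
\]
The right side tends to zero as $\eta$ concentrates at the origin. Hence $\frac1T\int_0^T|\phi|\to0$. Summing over the same countable family with summable weights produces a single set of density one along which the law converges.
\end{proof}

\appendix

\section{Some facts about entropy and stochastic order}

Write $\Ent(Q|P)=\E_Q\log(dQ/dP)$. Part (1) below consists of the entropy and Pinsker inequalities. Parts (2) and (3) are due to F\"ollmer \cite{Fol}; see also \cite{Leh}.

\begin{prop}\label{entropy}
\leavevmode
\begin{enumerate}
\item For probability measures $Q,P$ and $Z\in L^1(Q)$, we have $\E_QZ\le\Ent(Q|P)+\log\E_Pe^Z$. Also $|\E_QF-\E_PF|\le\|F\|_\infty\sqrt{2\Ent(Q|P)}$.
\item Let $B$ be a Brownian motion in $\R^d$ for some filtration, and let $\alpha$ be progressive. Given the initial $\sigma$-algebra, the law of $B+\int\alpha$ has expected entropy at most $\frac12\E\int|\alpha|^2$ relative to Wiener measure.
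\item If $Q$ has finite entropy relative to Wiener measure $P$, then under $Q$ the coordinate process is a Brownian motion plus an adapted drift $\int\alpha$, with $\frac12\E_Q\int|\alpha|^2=\Ent(Q|P)$.
\end{enumerate}
\end{prop}

\begin{prop}[Holley, Preston \cite{Pre}]\label{holley}
Suppose that positive probability densities on $\R^N$ satisfy $p_2(\xi\vee\eta)\,p_1(\xi\wedge\eta)\ge p_2(\xi)\,p_1(\eta)$ for all $\xi,\eta$. Then $p_2$ stochastically dominates $p_1$.
\end{prop}

\section{A Liouville inequality}\label{appB}

Let $\mathbf m$ be the $\sigma$-finite law of the free wave $c+p(y)+q(x)$, where $c$ has Lebesgue measure and $p,q$ are independent two-sided Brownian motions of variance $\frac12$ per unit length. It is translation invariant. At each time, $v$ is a standard Brownian path with Lebesgue distributed height, and $v_t$ is an independent standard white noise.

Let $\Omega$ be a compact convex polygon. Its lower and upper boundaries $\partial_-\Omega$ and $\partial_+\Omega$ are graphs over the same interval in $s$. A solution of
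\begin{equation}\label{cutoff}
\partial_t^2v-\partial_s^2v+1_\Omega V'(s,v)=0
\end{equation}
equals a free wave $\vin$ before $\Omega$ and a free wave $\vout$ after it.

\begin{lem}\label{liouville}
Let $F\ge0$ be a Borel function of the restriction of a free wave to a bounded set. Integrating over those $\vin$ for which \eqref{cutoff} has a solution,
\[
\int F(\vout)\exp\Big(\int_{\partial_+\Omega}V\,ds-\int_{\partial_-\Omega}V\,ds\Big)d\mathbf m(\vin)\le\int F\,d\mathbf m .
\]
\end{lem}

\begin{proof}
By finite speed of propagation we may work on a large interval with Neumann conditions. In the cosine basis the data have formal density $e^{-H_0}$, where $H_0=\frac12\int v_t^2+v_s^2$. Precisely, the mean of $v$ has Lebesgue measure and all other coordinates are independent Gaussians.

Let $\Pi_N$ be the Fej\'er means, and let $\vartheta_N$ be mollifications of $1_\Omega$ at scale $1/N$. Consider the Hamiltonian $H_0+\int\vartheta_NV(s,\Pi_Nv)\,ds$. The high modes evolve freely, which preserves their law. On the low modes the flow preserves Lebesgue measure wherever it is defined, and changes $H_0$ by
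\[
\mathcal W_N=\iint(\partial_t\vartheta_N)V(s,\Pi_Nv).
\]
Hence $\int F(v_{\mathrm{out},N})\,e^{-\mathcal W_N}\,d\mathbf m\le\int F\,d\mathbf m$.

If \eqref{cutoff} has a solution, Duhamel's formula and Gronwall's inequality show that the approximate solutions exist for large $N$ and converge uniformly to it. Their outgoing waves converge as well. The measures $\partial_t\vartheta_N$ have bounded mass and converge weakly to $ds|_{\partial_-\Omega}-ds|_{\partial_+\Omega}$. Fatou's lemma proves the claim for lower semicontinuous $F$, and outer regularity extends it to Borel $F$.
\end{proof}

\end{document}
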